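\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumitem,hyperref}
\usepackage[margin=1in]{geometry}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\VV}{\mathbb{V}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\rT}{\mathrm{T}}
\newcommand{\Db}{\mathbf{D}^{\mathrm{b}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tw}[1]{\langle #1\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ker}{Ker}
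\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newenvironment{aenumerate}{\begin{enumerate}[label={\textup{(\alph*)}}]}{\end{enumerate}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Exceptional bundles on Fano threefolds of minimal cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every exceptional vector bundle on a prime Fano threefold of genus~12,
or on the quintic del Pezzo threefold, belongs to a full exceptional collection.
The proof works for all Fano threefolds with~$b_2=1$ and~$b_3=0$ and answers a question of Polishchuk.
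\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper classifies exceptional vector bundles on the Fano threefolds~$V_5$ and~$V_{22}$:
all of them are obtained by mutations from the known ones.
The argument makes no use of automorphisms, and it applies to every smooth complex Fano threefold~$X$
with~$b_2=1$ and~$b_3=0$. These are:
\begin{itemize}
\item the projective space~$\P^3$ and the quadric~$Q^3$;
\item the quintic del Pezzo threefold~$V_5=\Gr(2,5)\cap\P^6$;
\item the prime Fano threefolds~$V_{22}$ of genus~12, which depend on six moduli.
\end{itemize}
Let~$H$ be the ample generator of~$\Pic(X)$, set~$L=-K_X$, and define~$n$ by~$H^2\cdot L=2n$.
The category~$\Db(X)$ has a full exceptional collection of four vector bundles, found by the authors in the last row:
\begin{equation*}
\begin{array}{|c|c|c|c|c|}
\hline
X & \P^3 & Q^3 & V_5 & V_{22}\\ \hline
L & 4H & 3H & 2H & H\\ \hline
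n & 2 & 3 & 5 & 11\\ \hline
\text{collection} & \text{Beilinson} & \text{Kapranov} & \text{Orlov} & \text{Kuznetsov}\\ \hline
\end{array}
\end{equation*}
A sheaf~$E$ is {\sf exceptional} if~$\Ext^\bullet(E,E)=\CC$.
We call it {\sf constructible} if it is a member of a full exceptional collection of vector bundles.

\begin{theorem}\label{thm:main}
Let~$X$ be a smooth complex Fano threefold with~$b_2=1$ and~$b_3=0$.
Then every exceptional coherent sheaf on~$X$ is constructible.
Equivalently, it is obtained from the standard exceptional collection by a sequence of mutations.
\end{theorem}

\begin{remark}
It follows that the orthogonal of an exceptional bundle~$E$ is generated by three exceptional bundles,
and that~$\Ext^{>0}(E,E(kL))=0$ for~$k\ge0$.
So on these threefolds the hypothesis~$\Ext^1(E,E(L))=0$ in~\cite[Theorem~1.2]{Pol} is automatic.
\end{remark}

The first half of the proof is a restriction theorem.
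Its point is that it covers the surfaces of higher Picard rank and the singular ones.

\begin{theorem}\label{thm:restriction}
Let~$X$ be very general in its deformation family and let~$\Pi\subset|L|$ be a very general net.
The pullback of an exceptional bundle on~$X$ to the minimal resolution of any member of~$\Pi$
is slope stable with respect to~$H$.
\end{theorem}

\subsection{Outline of the proof}

Let~$Y\to\P^1$ be the total space of a general pencil in~$\Pi$, that is, the blowup of~$X$ along the base curve~$C$.
There are three steps.

\subsubsection*{Step 1}
We prove Theorem~\ref{thm:restriction} in Section~\ref{sec:restriction}.
If it fails, the subobjects of largest phase for a suitable Bridgeland stability condition
single out finitely many $(-2)$-classes on each surface, and hence a Noether--Lefschetz curve in~$\Pi$.
A sum of two such classes with positive product is again such a class, so the largest ones have nonpositive products.
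This contradicts the Hodge--Riemann inequality for the cycle they define.

\subsubsection*{Step 2}
Constructible bundles give spherical twists on~$Y$ relative to~$\P^1$.
Since an exceptional bundle is stable on every fiber, one sequence of twists turns it into a constructible bundle
on all fibers at once (Proposition~\ref{prop:word}).
Thus its pullback to~$Y$ is encoded by an arc on a sphere with five punctures.

\subsubsection*{Step 3}
Simple arcs give constructible bundles.
In Section~\ref{sec:arcs} we show that the first self-crossing of any other arc prevents the corresponding object
from being trivial on the fibers of~$Y\to X$.

\subsection{History}

Constructibility of exceptional bundles on~$\P^2$ goes back to Dr\'ezet and Le Potier~\cite{DLP},
and on del Pezzo surfaces it is due to Kuleshov and Orlov~\cite{KO}.
For the threefolds above, transitivity of the braid group action was proved by Nogin~\cite{Nog}
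for semiorthonormal bases of~$\mathrm{K}_0$, by Polishchuk~\cite{Pol} for full exceptional collections of bundles,
and by Nordskova and Van den Bergh~\cite{NV} for all full exceptional collections.
These results start from a full collection. Polishchuk points out in~\cite[Section~1]{Pol}
that they do not classify exceptional bundles unless one knows the statement of Theorem~\ref{thm:main}.
On~$\P^3$, Gould~\cite{Gou} described the constructible bundles,
and Liu~\cite{Liu} excluded exceptional bundles of rank and degree~$(2d^2+1,d)$ with~$|d|\ge4$, and~$(27,11)$.

Liu's work is the closest to ours: he determines a hypothetical bundle on a pencil of quartics
and shows that it cannot descend.
Gluing rigid bundles over a linear system and descending along the blowup of its base locus
is also a technique of Bayer, Kuznetsov, and Macr\`i, see~\cite{BKM1} and~\cite[Section~6.4]{BKM2};
like them, we control K3 sections of~$V_{22}$ by Lazarsfeld's theorem.
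Restriction to a very general K3 section is Zube's idea~\cite{Zub}.
The hyperbolic picture in Step~2 comes from~\cite{Kaw,BB}, and the free group of twists with its Hurwitz action from~\cite{NV}.
Simplifying a spherical object by twisting in an extremal factor is used in~\cite{BDL}.
The trisection in Step~3 appears in~\cite{Gou}, and the intervals containing nonsimple arcs are McShane's gaps~\cite{McS}.

\subsection{Open questions}

We say nothing about exceptional objects that are not shifts of sheaves;
Step~1 needs the restrictions to lie in the heart of a stability condition.
We also do not treat threefolds with~$b_3\ne0$, for which Lemma~\ref{lem:small} can fail.

\subsection{Conventions}

Functors between derived categories are derived.
On a K3 surface with the nef and big class~$H$, the slope is~$\mu=\mathrm{c}_1\cdot H/(2n\rk)$.
We write~$[A]$ for the Mukai vector of~$A$ and~$\alpha\cdot\alpha'=-\chi(\alpha,\alpha')$ for the Mukai pairing.
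A {\sf root} is an algebraic class of square~$-2$.
Pullbacks of bundles from~$X$ keep their names, and~$F^{\oplus}$ is a finite direct sum of copies of~$F$.

\section{Preliminaries}\label{sec:prelim}

This section collects what we need about helices, anticanonical nets, and stability conditions.

\subsection{Helices}

A {\sf helix} is a sequence of vector bundles~$(E_i)_{i\in\ZZ}$ on~$X$ with~$E_{i+4}=E_i(L)$
such that~$(E_0,\dots,E_3)$ is a full exceptional collection.

\begin{theorem}[{\cite{Bon,BP,Pol}}]\label{thm:helices}
Let~$(E_i)$ be a helix.
\begin{aenumerate}
\item Any four consecutive terms form a full exceptional collection, and~$\Ext^{>0}(E_i,E_j)=0$ for~$i\le j$.
\item The left and right mutations of~$(E_i,E_{i+1})$ are given by exact sequences of bundles
\begin{gather*}
0\to E'\to\Hom(E_i,E_{i+1})\otimes E_i\to E_{i+1}\to0,\\
0\to E_i\to\Hom(E_i,E_{i+1})^\vee\otimes E_{i+1}\to E''\to0.
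\end{gather*}
Three successive right mutations take~$E_i$ to~$E_{i+4}$.
\item Any two full exceptional collections of bundles are related by mutations.
\item An exceptional sheaf on~$X$ is a stable bundle, and so is its restriction to a very general member of~$|L|$.
\end{aenumerate}
\end{theorem}

By~(b), for~$i\le j$ the bundle~$E_i$ is a subbundle of~$E_j^\oplus$, and~$E_j$ is a quotient of~$E_i^\oplus$.
By~(a) and Serre duality, $\Hom(E_i,E_{i-3})=\Ext^1(E_i,E_{i-7})=0$.
So if~$C$ is a complete intersection of two members of~$|L|$, the Koszul complex gives an injection
\begin{equation}\label{eq:on-c}
\Hom(E_i,E_{i+1})\hookrightarrow\Hom(E_i\vert_C,E_{i+1}\vert_C).
\end{equation}
Duals and twists of constructible bundles are constructible.
The standard collections thus provide all line bundles, bundles of rank~2 with any slope in~$\frac12+\ZZ$ if~$n\ge3$,
and bundles of rank~3 with any slope in~$\pm\frac13+\ZZ$ if~$n=11$.

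\begin{lemma}\label{lem:general}
It suffices to prove Theorem~\textup{\ref{thm:main}} for very general~$X$.
\end{lemma}

\begin{proof}
An exceptional bundle~$E$ extends to a family~$E_t$ over a neighborhood of~$X$ in its deformation space.
So does the standard collection, together with all its mutations, of which there are countably many.
If the very general~$E_t$ is constructible, then by Baire's theorem and semicontinuity
there is one constructible bundle~$E'$ of the same slope as~$E$ with~$\Hom(E_t,E'_t)\ne0$ for all~$t$.
Both~$E$ and~$E'$ are stable, so~$E\cong E'$.
\end{proof}

\subsection{A net of K3 surfaces}\label{ss:net}

From now on~$X$ and the net~$\Pi\subset|L|$ are very general.
A very general member of~$\Pi$ has Picard group~$\ZZ H$ by Moishezon's theorem.

All members of~$\Pi$ have at most singularities of type~$\mathrm A$.
Indeed, the variety of pairs~$(x,S)$ with~$S\in|L|$ singular at~$x$ is smooth of dimension~$\dim|L|-1$
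and maps birationally onto the discriminant.
The kernel of the differential of this map is the kernel of the Hessian of~$S$ at~$x$.
Hence the surfaces with a nonisolated singularity, or with a singularity of corank at least~2, have codimension at least~3.

Let~$q\colon B\to\Pi$ be the normal Galois covering that trivializes the monodromy modulo~3.
The local monodromy groups are finite, so they become trivial on~$B$,
and the family has simultaneous resolutions locally on~$B$.
We denote by~$S_b$ the resolved surface over~$b\in B$. The lattices~$\rH^\bullet(S_b,\ZZ)$ form a local system on~$B$.
Write
\begin{equation*}
\alpha=\bar\alpha+\xi_\alpha,\qquad \bar\alpha\in\Lambda_\QQ,\quad \xi_\alpha\in\VV=\Lambda_\QQ^\perp,
\qquad\text{where }\Lambda=\ZZ\oplus\ZZ H\oplus\ZZ.
\end{equation*}
The Hodge bundle is~$\lambda=q^*\cO_\Pi(1)$.
A local flat class~$\alpha$ with~$\xi_\alpha\ne0$ defines a nonzero local section~$\varpi_\alpha$ of~$\lambda^{-1}$.
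Its zero divisor~$\Gamma_\alpha$ is the locus where~$\alpha$ is algebraic.

\begin{lemma}\label{lem:net}
The surface~$B$ is smooth. At a very general point of any curve in~$B$ the Picard rank is at most~$2$.
Components of~$\Gamma_\alpha$ that do not lie over the discriminant are reduced.
\end{lemma}

\begin{proof}
Let~$S\in|L|$ have rational double points.
The cokernel of the map from first order deformations of~$(X,S)$ to those of~$S$
is the cokernel of~$\rH^1(T_X)\to\rH^1(T_X\vert_S)$.
It embeds into~$\rH^2(T_X(-L))=\rH^2(\Omega^2_X)=\CC$.
So the family of all pairs~$(X,S)$ is versal for polarized deformations of~$S$.
Its local Weyl covering is therefore smooth and submersive over the period domain,
where the classes in a rank~$k$ sublattice of~$\VV$ are algebraic along a smooth locus of codimension~$k$.
Now apply the theorems of Sard and Bertini to these countably many loci.
\end{proof}

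\begin{lemma}\label{lem:small}
If an algebraic class~$\alpha$ on~$S_b$ has~$\alpha^2\ge-2$ and~$\bar\alpha^2<0$, then~$\alpha$ is a root in~$\Lambda$.
\end{lemma}

\begin{proof}
We have~$\alpha^2=\bar\alpha^2+\xi_\alpha^2<0$, so~$\alpha$ is a root. Assume~$\xi_\alpha\ne0$; then~$-2<\xi_\alpha^2<0$.
Choose~$D=\pm\mathrm{c}_1(\alpha)+kH$ of degree~$d=D\cdot H\in[0,n]$.
From~$D^2=\xi_\alpha^2+d^2/2n$ we get
\begin{equation*}
D^2\ge0,\qquad d>0,\qquad d^2<2n(D^2+2).
\end{equation*}
Thus~$D$ and~$H-D$ both move, and their general members contain irrational curves.
Such a curve has degree at least~3, which settles~$n=2$.

For~$n=3$ or~$5$ let~$\cU$ be the dual of the spinor or tautological bundle of rank~2. Then
\begin{equation*}
\chi(\cU(-D))=\tfrac{n+1}2+D^2+2-d>\tfrac{(n-d)^2}{2n}\ge0,
\end{equation*}
so~$\cU(-D)$ or its dual~$\cU(D-H)$ has a section.
Hence a nonzero section of~$\cU$ on~$S_b$ vanishes on an irrational curve.
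It extends to~$X$ because~$\rH^1(\cU(-L))=0$. But there its zero locus is a line or a conic.

For~$n=11$ cut the surface with a very general member of~$|L|$.
The resulting smooth curve~$C$ of genus~12 lies on a K3 surface with Picard group~$\ZZ H$,
so every line bundle on~$C$ has~$h^0h^1\le12$ by~\cite[Corollary~1.4]{Laz}.
Sections of~$D$ and~$H-D$ restrict injectively to~$C$.
With~$e=\chi(\cO(D))\ge2$ this gives~$e(e+11-d)\le12$.
So either~$e=2$ and~$d\ge7$, or~$e=3$ and~$d\ge10$. Both contradict~$d^2<44(e-1)$.
\end{proof}

\subsection{Stability conditions}\label{ss:stab}

For~$z$ in the upper half-plane~$\HH$ set~$Z_z(\alpha)=e^{zH}\cdot\alpha$. If~$\alpha$ has rank~$r\ne0$ and slope~$\mu$, then
\begin{equation}\label{eq:z}
Z_z(\alpha)=-nr(z-\mu)^2+\bar\alpha^2/2r.
\end{equation}
A root~$v\in\Lambda$ has nonzero rank and is determined up to sign by its slope.
The function~$Z_z(v)$ vanishes at the {\sf hole}~$z_v=\mu+i/(|r|\sqrt n)$.
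The vertical segment from~$z_v$ down to the real axis, including~$z_v$, is its {\sf cut}.
By Lemma~\ref{lem:small}, for any other algebraic class with~$\alpha^2\ge-2$ and~$\bar\alpha\ne0$
the function~$Z_z(\alpha)$ has no zeros in~$\HH$.

On~$S_b$ fix a linear combination~$\rho$ of the contracted curves that is positive on each of them
(so~$\rho=0$ if there are none).
Let~$z$ vary in a compact set disjoint from the cuts, and let~$\eps\in\CC$ be small with~$\im\eps>0$.
The class~$\im(zH+\eps\rho)$ is ample.
By Lemma~\ref{lem:small} and~\cite[Sections~10--11]{Bri} there is a unique stability condition~$\sigma_{z,\eps}$
with central charge
\begin{equation*}
Z=Z_z+\eps\,\rho\cdot\mathrm{c}_1
\end{equation*}
for which all skyscraper sheaves are stable of phase~1.
Its heart~$\cP(0,1]$ is the tilt~$\langle\cF[1],\cT\rangle$.
Here~$\cT$ consists of the sheaves whose nonzero torsion free quotients have~$\im Z>0$,
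and~$\cF$ of the torsion free sheaves whose subsheaves have~$\im Z\le0$.
The subobjects of a torsion free sheaf~$G\in\cT$ are the maps~$A\to G$ from torsion free sheaves~$A\in\cT$ with kernel in~$\cF$.

We use two more standard facts.
Every root is the class of a $\sigma_{z,\eps}$-semistable object~\cite[Theorem~2.15]{BM}.
If~$A\subset G$ in the heart of a bounded t-structure, $\Hom(A,G/A)=0$, and~$\Ext^1(G,G)=0$,
then~$\Ext^1(A,A)=0$ (Mukai's lemma, see~\cite[Section~2]{BB}).

\section{Restriction to anticanonical surfaces}\label{sec:restriction}

Here we prove Theorem~\ref{thm:restriction}.
Fix an exceptional bundle~$E$ of rank~$r$, and let~$E_b$ be its pullback to~$S_b$.
It is spherical by Serre duality on~$X$. Denote its class by~$v\in\Lambda$ and its slope by~$\mu$.

\subsection{Choice of a heart}

For~$c\ge2r^{-2}$ consider the additive functions
\begin{equation*}
\theta(A)=\mathrm{c}_1(A)\cdot H-2n\mu\rk A\in\tfrac1r\ZZ,\qquad \kappa_c(A)=\tfrac1r\chi(A,E_b)-c\rk A.
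\end{equation*}
If~$c=r^{-2}+ny^2$ then~$Z_{\mu+iy}=-\kappa_c+iy\theta$.
For a stable torsion free sheaf~$A$ of class~$\alpha$ we have~$\alpha^2\ge-2$, and~\eqref{eq:z} gives
\begin{equation}\label{eq:kappa}
\kappa_c(A)=\frac{\theta(A)^2}{4n\rk A}-\frac{\bar\alpha^2}{2\rk A}-(c-r^{-2})\rk A.
\end{equation}
Together with Lemma~\ref{lem:small} this shows that
\begin{equation}\label{eq:slope-mu}
\kappa_c(A)\le-(c-2r^{-2})\rk A\qquad\text{if~$A$ is semistable of slope~$\mu$,}
\end{equation}
with equality only if all stable factors have class~$v$.
Equality holds for~$A=E_b$, so~$E_b$ is stable as soon as it is semistable.
\emph{For the rest of this section we assume that some~$E_b$ is not semistable.}

A {\sf test sheaf} is a torsion free sheaf~$A$ on some~$S_b$ with a map~$A\to E_b$ such that
\begin{equation}\label{eq:test}
\mu_{\min}(A)\ge\mu\ge\mu_{\max}(\Ker(A\to E_b))
\end{equation}
and~$\theta(A)>0$.
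Since~$E$ is a subbundle of a sum of line bundles on~$X$, there is~$\Theta>0$
such that~$\theta\le\Theta\rk$ on all subsheaves of all~$E_b$.
The same then holds on subsheaves of test sheaves, and a test sheaf has~$\theta(A)\le\Theta r$.
So it has boundedly many stable factors with~$\theta>0$, and by~\eqref{eq:kappa} and~\eqref{eq:slope-mu}
the quantity~$\kappa_c(A)+(c-2r^{-2})\rk A$ is bounded above. Hence the supremum
\begin{equation*}
f(c)=\sup\{\kappa_c(A)/\theta(A)\mid A\text{ is a test sheaf}\}
\end{equation*}
is attained for~$c>2r^{-2}$.
The function~$f\colon[2r^{-2},\infty)\to(-\infty,\infty]$ is convex and continuous, and decreases strictly to~$-\infty$.
Let~$f^\vee$ be the same function for~$E^\vee$.

If~$A\subset E_b$ is the nonzero part of the Harder--Narasimhan filtration with slopes greater than~$\mu$,
then~$A$ and~$(E_b/A)^\vee$ are test sheaves for~$E$ and~$E^\vee$ with the same~$\theta$.
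Since~$\kappa_c(E_b)=0$ at~$c=2r^{-2}$, we have~$f+f^\vee\ge0$ there.
So~$f+f^\vee$ vanishes at some~$c_0\ge2r^{-2}$. Replacing~$E$ by~$E^\vee$ if necessary, assume~$f(c_0)\ge0$.
Fix an irrational~$c$ slightly greater than~$c_0$, so that
\begin{equation}\label{eq:choice}
f(c)+f^\vee(c)<0,\qquad f(c)>-c/\Theta.
\end{equation}
Set~$\nu=\kappa_c-f(c)\theta$. Then~$\nu\le0$ on test sheaves, with equality for at least one of them. Also~$\nu(v)<0$, and
\begin{equation}\label{eq:chi}
\rk A>0,\quad 0\le\theta(A)\le\Theta\rk A,\quad \nu(A)\ge0\qquad\Longrightarrow\qquad\chi(A,E_b)>0.
\end{equation}
As~$c$ is irrational, the kernel of~$\nu$ on~$\Lambda_\QQ$ is a line.

Let~$z=\mu+iy$ correspond to~$c$; it lies above~$z_v$.
Define~$\phi\in(0,1)$ by requiring~$\im(e^{-i\pi\phi}Z_z)$ to be a positive multiple of~$\nu$.
On each~$S_b$ we use~$\sigma_{z,\eps}$ with~$\eps$ small of argument~$\pi\phi$.
Only the real part of~$e^{-i\pi\phi}Z$ depends on~$|\eps|$, so the categories
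\begin{equation*}
\cP(>\phi),\qquad \cA=\cP(\phi-1,\phi],\qquad \cC=\cP(\phi)
\end{equation*}
do not depend on it. The category~$\cC$ is a Serre subcategory of~$\cA$ of finite length.
A nonzero subobject of an object of~$\cA$ is {\sf special} if it lies in~$\cC$.

\begin{lemma}\label{lem:heart}
For every~$b$ we have~$E_b\in\cA$.
The special subobjects of~$E_b$ are exactly the test sheaves with~$\nu=0$,
and for them both inequalities in~\eqref{eq:test} are strict.
\end{lemma}

\begin{proof}
Suppose the truncation~$A\in\cP(>\phi)$ of~$E_b$ is nonzero, so that~$\nu(A)>0$.
For all small~$\eps$ it is a subobject in~$\cP(0,1]$ of the $\cT$-part of~$E_b$. Letting~$\eps\to0$ we get~\eqref{eq:test}.
By~\eqref{eq:slope-mu} we have~$\theta(A)\ne0$. So~$A$ is a test sheaf and~$\nu(A)\le0$, a contradiction.

Duality changes the sign of phases and turns~$\sigma_{z,\eps}$ into~$\sigma_{-\bar z,-\bar\eps}$.
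By~\eqref{eq:choice} the function~$\kappa_c+f(c)\theta$ is negative on test sheaves for~$E^\vee$.
The same argument shows that~$E_b^\vee$ has phases less than~$1-\phi$, so~$E_b\in\cA$.
It also shows that special subobjects are test sheaves.

Conversely, let~$A$ be a test sheaf with~$\nu(A)=0$.
If~$A$ had a quotient of slope~$\mu$, or the kernel had a subsheaf of slope~$\mu$,
removing the largest one would give a test sheaf with~$\nu>0$ by~\eqref{eq:slope-mu}.
So the inequalities are strict, and for small~$\eps$ the sheaf~$A$ is a subobject of the $\cT$-part of~$E_b$.
Its phases are then at most~$\phi$, and~$\nu(A)=0$ gives~$A\in\cC$.
\end{proof}

\subsection{Destabilizing roots}

Let~$\Psi_b$ be the set of classes~$\gamma$ with~$\gamma^2\ge-2$
that are nonempty sums of classes of special subobjects of~$E_b$.

\begin{lemma}\label{lem:roots}
Every~$\gamma\in\Psi_b$ is a root.
It is the class of a spherical object that is an iterated extension of special subobjects of~$E_b$,
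and~$\chi(\gamma,v)$ is at most the length of the largest special subobject.
\end{lemma}

\begin{proof}
Let~$A\in\cC$ be simple and spherical, with twist~$\rT_A$, and let~$G\in\cA$.
Then~$\rT_AG$ has $\cA$-cohomology in degrees~$0,1$, and~$\rT_A^{-1}G$ in degrees~$-1,0$, with
\begin{equation}\label{eq:twist}
\cH^1(\rT_AG)=A\otimes\Hom(G,A)^\vee,\qquad \cH^{-1}(\rT_A^{-1}G)=A\otimes\Hom(A,G).
\end{equation}

On~$\Ker\nu$ the function~$e^{-i\pi\phi}Z$ is real; call a class positive or negative according to its sign.
We claim that the reflection~$s_A$ preserves the sign of any nonzero class~$\gamma\ne\pm[A]$ with~$\gamma^2\ge-2$.
If~$\gamma^2\ge0$, the segment from~$\gamma$ to~$s_A\gamma$ consists of nonzero vectors of nonnegative square,
while~$\Ker Z$ is negative definite.
If~$\gamma$ and~$-s_A\gamma$ are positive roots, both are classes of objects of~$\cC$, and their sum is a multiple of~$[A]$.
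An object of~$\cC$ of class~$k[A]$ has~$\chi(A,-)>0$, so it has~$A$ as a subobject or a quotient,
and by induction it has no other composition factors. Thus~$\gamma=[A]$, which proves the claim.

Set~$E^0=E_b$. As long as~$E^{j-1}\in\cA$ has a special subobject, choose a simple one~$A_j$.
By Mukai's lemma the largest subobject filtered by~$A_j$ is rigid, so~$\chi(A_j,A_j)>0$ and~$A_j$ is spherical.
Set~$E^j=\rT_{A_j}E^{j-1}$.
The object~$E^{j-1}$ has only scalar endomorphisms and~$\nu(E^{j-1})=\nu(v)\ne0$, so~$\Hom(E^{j-1},A_j)=0$.
Hence~$E^j\in\cA$, $\Hom(A_j,E^j)=0$, and there is an exact sequence
\begin{equation}\label{eq:step}
0\to A_j\otimes\Hom(A_j,E^{j-1})\to E^{j-1}\to E^j\to A_j\otimes\Ext^1(A_j,E^{j-1})\to0.
\end{equation}

If~$G\subset E^j$ is special, then~$\rT_{A_j}^{-1}G\in\cC$ by~\eqref{eq:twist},
and the kernel of its map to~$E^{j-1}$ is a sum of copies of~$A_j$.
By induction the spherical object~$G_j=\rT_{A_1}^{-1}\cdots\rT_{A_{j-1}}^{-1}A_j$
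is an iterated extension of special subobjects of~$E_b$.
So~$\chi(A_j,E^{j-1})=\chi(G_j,E_b)>0$ by~\eqref{eq:chi}.
By~\eqref{eq:step} the length of the largest special subobject drops by at least this number at step~$j$.
Thus the process stops, and it remains to show that~$\gamma=[G_j]$ for some~$j$.

If~$G\subset E^0$ is special, then~$G'=\cH^0(\rT_{A_1}G)$ is a subobject of~$E^1$ by~\eqref{eq:twist},
and~$[G]=s_{A_1}[G']+k[A_1]$ with~$k\ge0$.
By induction~$[G]$, and hence~$\gamma$, is a nonnegative combination of the~$[G_j]$.
Apply~$s_{A_1},s_{A_2},\dots$ in turn.
The positive root~$[G_j]$ becomes negative at step~$j$.
It stays negative, since a later change of sign would give~$[G_j]=-[G_i]$.
So~$\gamma$ also becomes negative at some step~$j$, and the claim gives~$\gamma=[G_j]$.
\end{proof}

\begin{lemma}\label{lem:propagate}
Suppose that~$\gamma$ stays algebraic along a branch of a curve through~$b\in B$,
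and let~$b'$ be a very general point of this branch.
\begin{aenumerate}
\item If~$\gamma\in\Psi_b$ then~$\gamma\in\Psi_{b'}$ and~$\xi_\gamma\ne0$.
\item If the curve lies over the discriminant then~$\Psi_{b'}=\varnothing$.
\item If~$\gamma\in\Psi_{b'}$ then~$\gamma\in\Psi_b$.
\end{aenumerate}
\end{lemma}

\begin{proof}
(a) Let~$G$ be the object of class~$\gamma$ given by Lemma~\ref{lem:roots}.
By Lemma~\ref{lem:heart} it is a torsion free spherical sheaf, hence a bundle,
with~$\mu_{\min}(G)>\mu$ and with~$\theta\le\Theta\rk$ on its subsheaves. Also~$\Hom(E_b,G)=0$.
Since its determinant deforms, $G$ deforms to a bundle~$G'$ on~$S_{b'}$ with the same properties.
In particular~$G'\in\cP(0,1]$.

Let~$A\in\cP[\phi,1]$ be a nonzero subobject of~$G'$ with quotient in~$\cP(0,\phi]$.
Then~$\Hom(E_{b'},A)=0$, because~$E_{b'}$ has no maps to~$G'$ or to~$(G'/A)[-1]$.
By~\eqref{eq:chi} and Serre duality, $\Hom(A,E_{b'})\ne0$.
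Applied to the truncation of~$G'$ in~$\cP(>\phi)$, this shows that the truncation vanishes, so~$G'\in\cC$.
Applied to subobjects in~$\cC$, it shows by induction that~$G'$ is filtered by special subobjects of~$E_{b'}$.
Finally, if~$\xi_\gamma=0$ we can take for~$b'$ a very general point of~$B$.
There~$E_{b'}$ is stable and has no test sheaves, a contradiction.

(b) By Lemma~\ref{lem:net}, $\Pic(S_{b'})_\QQ$ is spanned by~$H$ and one contracted curve~$\delta$.
The sheaf~$D=\cO_\delta(-1)$ has~$\theta(D)=\nu(D)=0$.
Its truncation in~$\cP(>\phi)$ is, as in Lemma~\ref{lem:heart},
an extension of a subsheaf of~$D$ by a semistable sheaf of slope~$\mu$.
So it has~$\nu\le0$ and vanishes. Thus~$D\in\cC$.
Its composition factors have~$\theta=\nu=0$, so their classes are positive multiples of~$[D]$, and~$D$ is simple.

Suppose~$A\subset E_{b'}$ is a simple special subobject, of class~$\alpha\in\Psi_{b'}$.
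Since~$\RHom(D,E_{b'})=0$, formula~\eqref{eq:twist} shows that~$\rT_DA$ is a special subobject of~$\rT_DE_{b'}=E_{b'}$.
Now~$[A]+[\rT_DA]=2\bar\alpha$, and~$\bar\alpha^2\ge0$ by~(a) and Lemma~\ref{lem:small}.
This contradicts Lemma~\ref{lem:roots}.

(c) By~(b), the simultaneous resolution along the branch is an isomorphism outside finitely many curves in~$S_b$.
A special subobject of~$E_{b'}$ gives a map~$A\to E$, with kernel~$K$,
on the generic fiber over a discrete valuation ring dominating the branch.
We show that it specializes to a test sheaf; this suffices by Lemma~\ref{lem:heart}.
Let~$t$ be a uniformizer, and let~$\cT_0$ be the class of sheaves on~$S_b$
whose nonzero torsion free quotients have slope greater than~$\mu$.

Apply Langton's theorem~\cite[Theorem~2.B.1]{HL} to the Harder--Narasimhan factors of~$A$ and~$K$ on the unresolved family.
Pull back to the resolution, dividing by torsion for~$A$ and taking the reflexive hull for~$K$.
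We get a flat model~$A^0$ of~$A$ with special fiber in~$\cT_0$,
and a flat model~$K^\infty$ of~$K$ whose special fiber has no nonzero subsheaf in~$\cT_0$.
After rescaling, $A^0$ maps to~$E$.

If the kernel of~$A^i/tA^i\to E_b$ has a nonzero subsheaf~$N\in\cT_0$,
let~$A^{i+1}\supset A^i$ be~$t^{-1}$ times the preimage of~$N$.
It still maps to~$E$, its special fiber is in~$\cT_0$, and~$A^{i+1}/A^i\cong N$.
Suppose this never stops. The images in~$E$ stabilize, so from some index on
the kernels~$K^i$ increase strictly, with quotients in~$\cT_0$ killed by~$t$.
Rescale~$K^\infty$ to contain one such~$K^i$.
The map~$K^{i+1}/K^i\to t^{-1}K^\infty/K^\infty$ is zero, so by induction~$K^\infty$ contains all later kernels,
which is absurd. When the process stops, the special fiber is a test sheaf.
\end{proof}

\subsection{An intersection count}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:restriction}}]
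Some~$\Psi_b$ is nonempty by Lemma~\ref{lem:heart}.
If~$q(b)$ is a smooth member of~$\Pi$, nonzero objects of~$\cC$ have~$\theta\ge1/r$,
so~$\chi(\gamma,v)\le\Theta r^2$ on~$\Psi_b$ by Lemma~\ref{lem:roots}.
By Lemma~\ref{lem:propagate} this bound holds for all~$b$.
Let~$M>0$ be the largest value of~$\chi(\gamma,v)$ on all the~$\Psi_b$, and set
\begin{equation*}
\Gamma=\{(b,\alpha)\mid\alpha\in\Psi_b,\ \chi(\alpha,v)=M\}.
\end{equation*}
All these roots have the same projection~$\bar\alpha$, and~$\bar\alpha^2\ge0$ by Lemma~\ref{lem:small}.
By Lemma~\ref{lem:propagate}, near~$(b,\alpha)$ the set~$\Gamma$ is the divisor~$\Gamma_\alpha$,
and no component lies over the discriminant.
So~$\Gamma$ is a compact reduced curve in the covering space of~$B$ defined by the local system.
It is invariant under the Galois group, since its very general points are.

Let~$\alpha\ne\alpha'$ be two of its roots over the same point~$b$. Then
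\begin{equation}\label{eq:obtuse}
\alpha\cdot\alpha'\le0,
\end{equation}
for otherwise~$\alpha+\alpha'\in\Psi_b$ contradicts the choice of~$M$.
In particular~$\xi_{\alpha'}\ne-\xi_\alpha$, so~$\Gamma_\alpha$ and~$\Gamma_{\alpha'}$ have no common component by Lemma~\ref{lem:net}.

The local sums~$\sum\Gamma_\alpha$ and~$\sum\Gamma_\alpha\otimes\xi_\alpha$ define a divisor~$D$ on~$B$
and a class~$\eta\in\rH^2(B,\VV)$.
Being Galois invariant, $D$ is numerically proportional to~$\lambda$, so~$D^2\ge0$.
The class~$\eta$ has type~$(2,2)$ for Deligne's Hodge structure on~$\rH^2(B,\VV)$, see~\cite[Section~2]{Zuc}.
It is primitive: $\eta\cup\mathrm{c}_1(\lambda)\in\rH^4(B,\VV)$ is a global rational section of~$\VV$ of type~$(1,1)$,
and the very general Picard rank is~1.
The Hodge--Riemann relations give~$\eta^2\ge0$.
Since the normal bundle of~$\Gamma$ is~$\lambda^{-1}$ and~$\alpha^2=-2$, we obtain
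\begin{equation}\label{eq:count}
0\le\bar\alpha^2D^2+\eta^2=2\deg\lambda\vert_\Gamma+
\sum_b\sum_{\alpha\ne\alpha'}(\alpha\cdot\alpha')\,(\Gamma_\alpha\cdot\Gamma_{\alpha'})_b,
\end{equation}
where the inner sum is over ordered pairs of points of~$\Gamma$ above~$b$.

For~$(b,\alpha)\in\Gamma$ let~$\Delta(b,\alpha)$ be the set of effective $(-2)$-classes~$\delta$ on~$S_b$
with~$\delta\cdot H=0$ and~$\delta\cdot\alpha\ne0$.
The reflection in~$\delta$ is a local monodromy, so~$(b,\alpha')\in\Gamma$ for~$\alpha'=\alpha+(\alpha\cdot\delta)\delta$.
By~\eqref{eq:obtuse} we have~$\alpha\cdot\delta=\pm1$ and~$\alpha\cdot\alpha'=-1$.
Moreover~$(\Gamma_\alpha\cdot\Gamma_{\alpha'})_b=(\Gamma_\alpha\cdot\Gamma_\delta)_b$.
Keeping only these terms in~\eqref{eq:count} gives
\begin{equation}\label{eq:few}
\sum_{(b,\alpha)\in\Gamma}\ \sum_{\delta\in\Delta(b,\alpha)}(\Gamma_\alpha\cdot\Gamma_\delta)_b\le2\deg\lambda\vert_\Gamma.
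\end{equation}

We prove the opposite strict inequality on the normalization~$\Gamma'$ of each component of~$\Gamma$.
At a general point of~$\Gamma_\delta$ the map~$q$ is a double covering whose involution acts by the reflection in~$\delta$.
As a section of~$q^*\Omega_\Pi$, the form~$\mathrm{d}\varpi_\alpha$ has at most a simple pole there,
and no pole if~$\alpha\cdot\delta=0$.
Let~$T$ be the divisor on~$\Gamma'$ given at~$(b,\alpha)$ by~$\prod_{\delta\in\Delta(b,\alpha)}\varpi_\delta$.
Since~$\Gamma$ is reduced, $\mathrm{d}\varpi_\alpha$ defines a nonzero map on~$\Gamma'$
\begin{equation*}
\lambda^{2}(-T)\to q^*(\Omega_\Pi(1))\subset\rH^0(\cO_\Pi(1))\otimes\cO_{\Gamma'}.
\end{equation*}
Its value at a general point is the equation of the tangent line to~$q(\Gamma')$.
Therefore~$\deg T>2\deg\lambda\vert_{\Gamma'}$, unless~$q(\Gamma')$ is a line.

Suppose it is a line. As~$\Pi$ is very general, this line is a general pencil in a hyperplane of~$|L|$.
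Its base curve is smooth and connected, so by the invariant cycle theorem
its monodromy invariants in~$\rH^2$ are the multiples of~$H$.
But a very general member of this pencil carries exactly one root of~$\Gamma$.
So~$\xi_\alpha\ne0$ is invariant, which is impossible. Thus~\eqref{eq:few} fails, and the theorem follows.
\end{proof}

\section{Twists along a pencil}\label{sec:pencil}

In this section we express an exceptional bundle through constructible ones on the total space of a pencil.

\subsection{Relative twists}

Fix a general pencil in~$\Pi$ with base curve~$C$.
Let~$Y\subset X\times\P^1$ be its total space, with projections~$p\colon Y\to X$ and~$\pi\colon Y\to\P^1$.
Write~$F\tw k=F\otimes\pi^*\cO(k)$ and~$\RHom_\pi=\pi_*\mathrm{R}\mathcal{H}om$. We have~$\omega_\pi=\cO\tw1$.

An exceptional bundle~$A$ has~$\RHom_\pi(A,A)=\cO\oplus\cO(-1)[-2]$.
It defines an autoequivalence~$\rT_A$ of~$\Db(Y)$, see~\cite{AL}, with functorial triangles
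\begin{equation*}
A\otimes\pi^*\RHom_\pi(A,F)\to F\to\rT_AF,\qquad
\rT_A^{-1}F\to F\to A\otimes\pi^*\RHom_\pi(F,A)^\vee.
\end{equation*}
On each resolved fiber it induces the usual spherical twist. In the notation of Theorem~\ref{thm:helices},
\begin{equation}\label{eq:mutations}
\rT_A^{-1}A=A\tw1[1],\qquad \rT_{E_i}E_{i+1}=E'[1],\qquad \rT_{E_{i+1}}^{-1}E_i=E''[-1].
\end{equation}
The twist of the restriction functor~$\Db(X\times\P^1)\to\Db(Y)$ factors along a helix~\cite[Section~4]{HLS}:
\begin{equation}\label{eq:coxeter}
\rT_{E_i}\rT_{E_{i+1}}\rT_{E_{i+2}}\rT_{E_{i+3}}(F)\cong F(-L)\tw{-1}[2].
\end{equation}
We write~$F\sim F'$ if~$F\cong F'\tw k[s]$ for some~$k,s\in\ZZ$.

\subsection{Moving the stability condition}

The next two lemmas take place on a fixed~$S_b$.

\begin{lemma}\label{lem:no-wall}
Let~$F$ be an object whose class is a root~$v\in\Lambda$.
Let~$W\subset\HH$ be a compact connected set disjoint from the cuts,
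such that no geodesic segment~$[z,z_v)$ with~$z\in W$ contains a hole.
Then for small~$\eps$ the $\sigma_{z,\eps}$-stability of~$F$ does not depend on~$z\in W$ or on~$\eps$.
\end{lemma}

\begin{proof}
Otherwise~$F$ is strictly semistable along a sequence of parameters tending to some~$(z,0)$.
The classes of its stable factors have square at least~$-2$ and bounded central charge, so they lie in a finite set.
Pass to a subsequence on which the list~$\alpha_1,\dots,\alpha_m$ of those with~$\bar\alpha_i\ne0$ is constant.
Then~$\sum\bar\alpha_i=v$, and the ratios~$Z_z(\alpha_i)/Z_z(v)$ are positive with sum~1.
Numerical walls for~$v$ are geodesics through~$z_v$, so the ratios stay real along~$[z,z_v)$.
They do not vanish there, so they stay in~$(0,1]$.
Hence~$Z_{z_v}(\alpha_i)=0$, that is, $\bar\alpha_i$ is a positive multiple of~$v$.
By Lemma~\ref{lem:small}, $\alpha_i=v$. Thus~$F$ has only one stable factor, a contradiction.
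\end{proof}

For a constructible bundle~$R$ of rank~$r$ and slope~$\mu$, with hole~$z_R$, set
\begin{equation*}
s_R(z)=\mu-\frac1{nr^2(z-\mu)},\qquad j_R(z)=-nr^2(z-\mu)^2.
\end{equation*}
The map~$s_R$ is the half-turn about~$z_R$, and~$Z_z\circ\rT_R=j_R(z)Z_{s_R(z)}$.
Let~$\cD_R$ be the open half-disc~$|j_R|<1$; the hole~$z_R$ is the top of its boundary.
If~$v\in\Lambda$ is a root, then~$\rT_R^{\pm1}$ multiplies~$|\rk v|$ by~$|j_R(z_v)|$.

\begin{lemma}\label{lem:cross}
Let~$z\in\partial\cD_R$ with~$\re z<\mu$, and assume the arc from~$z$ to~$s_R(z)$ meets the cuts only at~$z_R$.
Let~$\eps$ be a small positive multiple of~$i\sqrt{j_R(z)}$, with the principal square root.
Then~$F$ is $\sigma_{z,\eps}$-stable if and only if~$\rT_R^{-1}F$ is $\sigma_{s_R(z),\,\eps/j_R(z)}$-stable.
\end{lemma}

\begin{proof}
We show that~$\rT_R^{-1}\sigma_{z,\eps}$ and~$\sigma_{s_R(z),\,\eps/j_R(z)}$ agree up to the action of~$\CC$.
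Their central charges are proportional, and stability conditions are locally determined by central charges.
So we may move~$z$ along the arc, and then around~$z_R$, until it lies just to the left of the cut of~$R$, slightly below~$z_R$.

On the cut we reach the boundary of the geometric chamber, and by Lemma~\ref{lem:small} only~$[R]$ defines a wall there.
By~\cite[Theorem~12.1]{Bri} the stable factors of every skyscraper sheaf~$\cO_x$ on this wall
are a spherical bundle~$A$ of class~$[R]$ and~$\rT_A\cO_x$.
The bundle~$A$ lies in~$\cT$ just to the left of the wall, so it is slope semistable for the ample class~$\im(zH+\eps\rho)$.
By Theorem~\ref{thm:restriction}, $R$ is stable for this class when~$\eps$ is small, and~$\chi(A,R)=2$ gives~$A\cong R$.
So all~$\rT_R\cO_x$ are stable of the same phase near the wall, and the uniqueness in Section~\ref{ss:stab} concludes the proof.
\end{proof}

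\begin{proposition}\label{prop:word}
For every exceptional bundle~$E$ there are constructible bundles~$R_0,\dots,R_m$
such that~$E\sim\rT_{R_m}^{\pm1}\cdots\rT_{R_1}^{\pm1}R_0$ on~$Y$.
\end{proposition}

\begin{proof}
Let~$\cD\subset\HH$ be the complement of the half-discs~$\cD_R$ for the constructible bundles
of rank at most~$1,1,2,3$ when~$n=2,3,5,11$, respectively.
Its vertices~$x+iy$ are as follows:
\begin{equation*}
\begin{array}{|c|c|c|c|c|}
\hline
n & 2 & 3 & 5 & 11\\ \hline
x\bmod\ZZ & 1/2 & 1/2 & \pm2/5 & \pm19/66,\ \pm25/66\\ \hline
ny^2 & 1/2 & 1/4 & 1/5 & 35/396\\ \hline
\end{array}
\end{equation*}
They have equal heights, so~$s_R$ preserves the side of~$\cD$ on~$\partial\cD_R$.
A hole in~$\cD$ has rank at most~$1,2,2,3$, respectively.
Hence it is the hole of a constructible bundle and lies on~$\partial\cD$, and~$\cD$ meets the cuts only at these holes.

Let~$v$ be the class of~$E_b$.
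For~$z$ vertically above~$z_v$ and~$\eps$ small, $E_b$ is a slope stable bundle with~$\im Z=0$ by Theorem~\ref{thm:restriction},
so it is $\sigma_{z,\eps}$-stable.
Take such a~$z$ in the interior of~$\cD$.
Perturb it so that~$[z,z_v)$ avoids all holes and all images of the vertices under the group generated by the~$s_R$.
Now move towards~$z_v$. By Lemma~\ref{lem:no-wall} stability is preserved while we stay in~$\cD$.
If the geodesic leaves~$\cD$ through the side of~$R$, then~$z_v\in\cD_R$.
In that case apply~$s_R$ to the geodesic and~$\rT_R^{\pm1}$ to the object.
By Lemma~\ref{lem:cross} we again have an object stable at a point of~$\cD$, and the absolute value of the rank has dropped.

After finitely many steps we get an object~$F$ on~$Y$ with the following property.
On each resolved fiber it has the class of a constructible bundle~$R_0$ up to sign, and it is stable at a point near~$z_{R_0}$.
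The sequence of twists is the same for all fibers.
The bundle~$R_0$ is stable at that point too, by Theorem~\ref{thm:restriction}
and Lemma~\ref{lem:no-wall} applied to a small arc around~$z_{R_0}$.
Since~$\chi(R_0,R_0)=2$, the object~$F$ is a shift of~$R_0$ on each resolved fiber.
The singularities are rational, so the same holds on each fiber of~$\pi$.
The shift is then constant, and base change gives~$F\sim R_0$.
\end{proof}

\section{Arcs and descent}\label{sec:arcs}

In this section we decide which of the objects in Proposition~\ref{prop:word} come from~$X$, and deduce Theorem~\ref{thm:main}.

\subsection{The object of an arc}

Let~$\HH\to\Sigma$ uniformize a sphere with five punctures, and let~$\mathbf G$ be the deck group.
(This half-plane is unrelated to the one used for stability conditions.)
Assume~$\infty$ lies over the first puncture.
An {\sf arc} is a point~$\beta\in\RR$ over one of the other four.
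It is {\sf simple} if the geodesic from~$\infty$ to~$\beta$ embeds into~$\Sigma$.

Four disjoint simple arcs~$e_0<\dots<e_3$ to the four punctures, taken within one period at~$\infty$,
give a {\sf basis}~$t_0,\dots,t_3$ of the free group~$\mathbf G$.
Here~$t_i$ generates the stabilizer of~$e_i$, and~$\tau=(t_0t_1t_2t_3)^{-1}$ is the translation by one period to the right.
Set~$e_{i+4}=\tau e_i$ and~$t_{i+4}=\tau t_i\tau^{-1}$.
Every simple arc belongs to a basis.
The bases form one orbit under the Hurwitz moves~$(t_i,t_{i+1})\mapsto(t_{i+1},t_{i+1}^{-1}t_it_{i+1})$.

Fix a basis and a helix, and let~$t_i$ act on~$\Db(Y)$ by~$\rT_{E_i}$.
For an arc~$\beta=we_i$ set~$F_\beta=w(E_i)$.
By~\eqref{eq:mutations} and~\eqref{eq:coxeter} this is well defined up to~$\sim$, and Hurwitz moves correspond to mutations.
So every basis comes with a helix, and simple arcs give constructible bundles.

\begin{theorem}\label{thm:simple}
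If~$F_\beta\sim E$ for a vector bundle~$E$ on~$X$, then~$\beta$ is simple.
\end{theorem}

The proof occupies the next two subsections. Given a basis and~$k\in\{1,2,3\}$, set
\begin{equation*}
g_k=(t_{1-k}\cdots t_0)^{-1},\qquad a_k=g_ke_{-k},\qquad c_k=g_k\infty,\qquad a_0=e_0.
\end{equation*}
The arcs~$a_0,\dots,a_3$ form a basis, and~$a_3=e_1$.
Its helix~$(P_i)$ has~$P_0=E_0$ and~$P_3=E_1$, and~$P_k$ is the right mutation of~$E_{-k}$ through~$E_{1-k},\dots,E_0$.
Since~$g_ke_{1-k}=a_{k-1}$ and~$g_k$ preserves the cyclic order,
\begin{equation}\label{eq:intervals}
g_k(e_{1-k},+\infty)=(a_{k-1},c_k),\qquad g_k(-\infty,e_{-k})=(c_k,a_k).
\end{equation}

\subsection{Factoring morphisms through an arc}

For~$x\in C$ let~$\ell_x=p^{-1}(x)$. It is a section of~$\pi$ with normal bundle~$\cO\oplus\cO(-1)$.
Hence a bundle~$A$ on~$X$ has
\begin{equation*}
\Hom(A,\cO_{\ell_x})=A_x^\vee,\qquad \Hom(\cO_{\ell_x}\tw{-1}[-2],A)=A_x.
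\end{equation*}
Fix~$k$ and define two normalizations of the functor~$g_k$ and an object~$K_x$ by
\begin{equation*}
\Phi=g_k\tw{-1}[k-2],\qquad \Phi'=g_k[k],\qquad K_x=\Phi(\cO_{\ell_x})=\Phi'(\cO_{\ell_x}\tw{-1}[-2]).
\end{equation*}
By~\eqref{eq:mutations} we have~$\Phi(E_{1-k})=P_{k-1}$ and~$\Phi'(E_{-k})=P_k$.
So elements~$\psi\in(E_{1-k})_x^\vee$ and~$u\in(E_{-k})_x$ give morphisms
\begin{equation}\label{eq:through}
P_{k-1}\xrightarrow{\ \Phi(\psi)\ }K_x\xrightarrow{\ \Phi'(u)\ }P_k.
\end{equation}
The functor~$\Phi$ and relative Serre duality identify
\begin{equation*}
\Hom(P_{k-1},P_k)\cong\Ext^2_Y(E_{1-k},E_{-k}\tw1)\cong\Hom(E_{-k},E_{1-k})^\vee,
\end{equation*}
and the composition~\eqref{eq:through} is the functional~$s\mapsto\psi(s(x)u)$.
By~\eqref{eq:on-c}, these compositions span~$\Hom(P_{k-1},P_k)$ as~$x,\psi,u$ vary.
By Theorem~\ref{thm:helices}(b), for each~$\psi\ne0$ some~$u$ makes the composition nonzero.

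For a bundle~$A$ on~$X$ and~$F\in\Db(Y)$, write~$A\prec F$
if some embedding of~$A$ as a subbundle of a bundle on~$X$ factors on~$Y$ through~$F^\oplus$.
Write~$F\prec A$ if some surjection from a bundle on~$X$ onto~$A$ factors through~$F^\oplus$.
In a helix, $E_j\prec F$ implies~$E_i\prec F$ for~$i\le j$, and dually.
Restricting to~$\ell_x$, we see that for a bundle~$E$ on~$X$ and~$A\ne0$
\begin{equation}\label{eq:normal}
A\prec E\tw w[s]\quad\Longrightarrow\quad w=s=0.
\end{equation}

\begin{lemma}\label{lem:step}
If~$E_{1-k}\prec F$, then~$P_{k-1}\prec\Phi F\prec P_k$.
If~$F\prec E_{-k}$, then~$P_{k-1}\prec\Phi'F\prec P_k$, and every~$\Phi'(u)$ factors through~$(\Phi'F)^\oplus$.
\end{lemma}

\begin{proof}
In the first case every~$\psi$ factors through~$F^\oplus$, and in the second case every~$u$ does.
So all compositions~\eqref{eq:through} factor through~$(\Phi F)^\oplus$, respectively~$(\Phi'F)^\oplus$.
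Hence so do the evaluation and coevaluation maps of the pair~$(P_{k-1},P_k)$.
\end{proof}

\begin{proposition}\label{prop:between}
For any basis and any arc~$\beta\in(e_i,e_{i+1})$ there is~$F\sim F_\beta$ with~$E_i\prec F\prec E_{i+1}$.
\end{proposition}

\begin{proof}
The geodesics~$(e_j,e_{j+1})$ project to four disjoint embedded geodesics in~$\Sigma$,
which bound a disc around the first puncture.
We use induction on the number of their lifts that separate~$\beta$ from~$\infty$, and we may assume~$i=0$.
If~$\beta=a_1$ or~$a_2$, take~$F=P_1$ or~$P_2$.
Otherwise~$\beta=g_k\beta'$ for some~$k$ and some~$\beta'\notin[e_{-k},e_{1-k}]$, by~\eqref{eq:intervals}.
The lifts separating~$\beta'$ from~$\infty$ are mapped by~$g_k$ to lifts below~$(a_{k-1},a_k)$
that separate~$\beta$ from~$\infty$, and~$(e_0,e_1)$ is one more such lift.
So either~$\beta'$ is one of the~$e_j$, or the induction hypothesis applies to it.
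In both cases some~$F'\sim F_{\beta'}$ satisfies~$E_{1-k}\prec F'$ or~$F'\prec E_{-k}$. Now use Lemma~\ref{lem:step}.
\end{proof}

Let~$\iota\colon K_x\to P_k\otimes(E_{-k})_x^\vee$ be the morphism with components~$\Phi'(u)$.

\begin{corollary}\label{cor:right}
Let~$\beta_0>c_k$ be an arc and~$x\in C$.
There is~$F_0\sim F_{\beta_0}$ such that~$E_{1-k}\prec F_0$, and there are morphisms
\begin{equation}\label{eq:test-map}
K_x\to F_0^\oplus\to A
\end{equation}
whose composition is~$\iota$ followed by an embedding as a subbundle of a bundle~$A$ on~$X$.
\end{corollary}

\begin{proof}
If~$\beta_0<a_k$, use~\eqref{eq:intervals}, Proposition~\ref{prop:between}, and the second part of Lemma~\ref{lem:step}.
If~$\beta_0\ge a_k$, Proposition~\ref{prop:between} for the basis~$(a_i)$ gives~$P_k\prec F_0$.
In both cases~$P_{k-1}\prec F_0$, hence~$E_0\prec F_0$ and~$E_{1-k}\prec F_0$.
\end{proof}

\subsection{The first self-crossing}

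\begin{proof}[Proof of Theorem~\textup{\ref{thm:simple}}]
Suppose~$\beta$ is not simple, and follow its geodesic in~$\Sigma$ until it first meets itself.
We get an embedded loop with a tail. Its class~$g\in\mathbf G$ moves the vertical line over~$\beta$ to a line crossing it.
So~$g$ is not a power of~$\tau$, and the loop surrounds~$k\in\{1,2,3\}$ of the four punctures.
Drawing~$k$ arcs along the tail into the loop, we find a basis with~$g^{\pm1}=g_k$.

By~\eqref{eq:intervals} the points~$g_k^m\infty$, $m\ge1$, decrease to a fixed point of~$g_k$.
The intervals~$I_m=g_k^m(c_k,+\infty)$, $m\in\ZZ$, cover all arcs outside the closed interval between the fixed points.
The crossing means that~$\beta$ lies strictly between~$c_k$ and~$g_k\beta$.
This fails between the fixed points, and on~$I_0$ and~$I_{-1}$.
Reflecting the half-plane and dualizing all objects exchanges the cases~$m\ge1$ and~$m\le-2$,
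because~$(\rT_AF)^\vee=\rT_{A^\vee}^{-1}(F^\vee)$. So we may assume
\begin{equation*}
\beta=g_k^m\beta_0,\qquad m\ge1,\qquad \beta_0>c_k.
\end{equation*}
Fix~$x\in C$, write~$K=K_x$, and take~$F_0$ from Corollary~\ref{cor:right}.
Applying Lemma~\ref{lem:step} repeatedly we get~$P_{k-1}\prec\Phi^mF_0$, so~\eqref{eq:normal} gives
\begin{equation}\label{eq:equal}
\Phi^mF_0\cong E.
\end{equation}

\emph{Assume first that~$k\le2$.}
The triangles defining the inverse twists give a natural transformation~$g_k\to\mathrm{id}$.
We claim that the cone of~$g_k^mK\to K$ has cohomology sheaves only in negative degrees.

If~$k=1$, then~$\RHom_\pi(K,E_0)=\RHom_\pi(\cO_{\ell_x},E_0)$ is a bundle in degree~2.
So the cone of~$g_1K\to K$ is a sum of objects~$E_0\tw w[2]$, and~$g_1E_0=E_0\tw1[1]$.
If~$k=2$, let~$(A_j)$ be the sequence of bundles obtained by iterated mutations of the pair~$(A_{-1},A_0)=(E_{-1},E_0)$.
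Then~$g_2A_j=A_{j+2}\tw1$, so each~$\RHom_\pi(K,A_j)$ is a bundle in degree~2.
Since~$\rT_{A_{-1}}A_0=A_{-2}[1]$, the cone of~$g_2K\to K$ is an extension of objects~$A_{-1}\tw w[2]$ and~$A_0\tw w[1]$.
In both cases the powers of~$g_k$ keep the cone in negative degrees, which proves the claim.

Thus~$\cH^0(g_k^mK)\to\cH^0(K)$ is surjective.
By~\eqref{eq:through} and~\eqref{eq:on-c}, the map~$\cH^0(K)\to A$ induced by~\eqref{eq:test-map}
does not vanish identically on~$p^{-1}(C)$. So neither does~$\cH^0(g_k^mK)\to A$.
By naturality and~\eqref{eq:equal}, this map factors through a sum of copies of
\begin{equation*}
\cH^0(g_k^mF_0)=\cH^0\bigl(E\tw m[m(2-k)]\bigr).
\end{equation*}
For~$k=1$ this sheaf is zero. For~$k=2$ it is~$E\tw m$, and every map~$E\tw m\to A$ vanishes on all the curves~$\ell_{x'}$.
This is a contradiction.

\emph{Now assume that~$k=3$.}
Put~$R=E_1=P_3$. By~\eqref{eq:coxeter} we have~$\Phi F=\rT_R(F(L))[-1]$, so there is a triangle
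\begin{equation}\label{eq:phi}
\Phi F\to R\otimes\pi^*\RHom_\pi(R,F(L))\to F(L).
\end{equation}
In particular~$K=\Ker(R\otimes R_x^\vee\to\cO_{\ell_x})$, and~$\iota$ is the inclusion.
Call an object {\sf nonnegative} if its derived restrictions to all fibers of~$\pi$,
and to all points outside~$\ell_x$, have no negative cohomology.
By~\eqref{eq:phi} and base change, $\Phi$ preserves this property.
Both~$K$ and the cokernel of the injection~$K\to A$ are nonnegative.
Hence for~$x'\ne x$ in~$C$ the sheaves
\begin{equation*}
V_j=\cH^0(\Phi^jK\vert_{\ell_{x'}}),\qquad j\ge0,
\end{equation*}
are vector bundles on~$\P^1$, and~$V_m$ injects into~$\cH^0(\Phi^mA\vert_{\ell_{x'}})$.
By~\eqref{eq:test-map} and~\eqref{eq:equal} this injection factors through~$E^\oplus\vert_{\ell_{x'}}$.
So~$V_m$ is a subsheaf of a trivial bundle.

Let~$J=\Ker(R\otimes R_x^\vee\to\cO_x)$ on~$X$; then~$\RHom(R,J)=0$.
For any~$J'\in\Db(X)$ with~$\RHom(R,J')=0$ we have~$\RHom_\pi(R,p^*J'(L))=\RHom(R,J'(L))\otimes\cO$.
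So by~\eqref{eq:phi} the object~$\Phi(p^*J')$ is the pullback of an object with the same vanishing.
Therefore~$\Phi^m(p^*J)$ is pulled back from~$X$.
The complex~$p^*\cO_x$ has cohomology~$\cO_{\ell_x}$ in degree~0 and~$\cO_{\ell_x}\tw{-1}$ in degree~$-1$,
which gives a triangle~$\cO_{\ell_x}\tw{-1}\to p^*J\to K$.
Applying~$\Phi^m$ and restricting to~$\ell_{x'}$, we obtain an exact sequence
\begin{equation*}
0\to V_{m-1}(-1)\to\cO_{\P^1}^\oplus\to V_m.
\end{equation*}
Thus~$V_{m-1}(-1)$ is the kernel of a map of trivial bundles, so it is trivial.
In particular~$\Hom(V_{m-1},\cO)=0$ for all~$x'\ne x$.

On the other hand, for every~$j\ge0$ some nonzero map~$P_2\to P_3$ factors through~$\Phi^jK$.
For~$j=0$ this is~\eqref{eq:through}.
Given such a map for~$j$, it is nonzero at a general point~$x'\in C$ by~\eqref{eq:on-c}.
Since~$P_2$ is a quotient of~$E_{-2}^\oplus$, some nonzero~$\psi\colon E_{-2}\to\cO_{\ell_{x'}}$ factors through~$\Phi^jK$.
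Then~\eqref{eq:through} at~$x'$, for suitable~$u$, is a nonzero map that factors through~$\Phi^{j+1}K$.
Taking~$j=m-1$ and restricting to a general~$\ell_{x'}$ gives a nonzero map~$V_{m-1}\to\cO$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:main}}]
An exceptional sheaf~$E$ is a bundle by Theorem~\ref{thm:helices}(d),
and by Lemma~\ref{lem:general} we may assume that~$X$ is very general.
By Theorem~\ref{thm:helices}(c), every constructible bundle is the object of an arc, and its twist comes from~$\mathbf G$.
So Proposition~\ref{prop:word} gives~$E\sim F_\beta$ for some arc~$\beta$.
By Theorem~\ref{thm:simple} this arc is simple, hence~$E\sim R$ for a constructible bundle~$R$.
Both are bundles that are trivial on~$\ell_x$, so~$p^*E\cong p^*R$, and therefore~$E\cong R$.
\end{proof}

\end{document}
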